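\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{problem}{Problem}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\eps}{\varepsilon}

\title[Unipotent periods and nonlinear twists on $\GL(4)$]{Unipotent periods and nonlinear twists \\ of cusp forms on $\GL(4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Ren and Ye used Voronoi summation to estimate sums of the coefficients $\lambda(n)$ of a cusp form on $\GL(m)$ against $e(\alpha n^\beta)$. When $m=4$ and $\beta=1/2$, the dual sum is as long as the original one and their estimate is trivial. Here we show that every cusp form of level one on $\GL(4)$ satisfies
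$\sum_{n\leq X}\lambda(n)e(\alpha\sqrt n)\ll(1+|\alpha|)^{3/4}X^{7/8+\eps}$
for all real $\alpha$. We also obtain cancellation against Kloosterman sums to a prime modulus $q$, uniformly in their parameter, in sums of length $q^{3/2+\eps}$. Both results come from one bound for the Fourier coefficients of an automorphic form along a Heisenberg group.
\end{abstract}
\maketitle

\section{Introduction}

Let $\pi$ be a cuspidal automorphic representation of $\GL(m)$ over $\mathbb{Q}$, and let $\lambda(n)$ be the coefficients of its standard $L$-function. We are concerned with the exponential sums
\begin{equation*}
S(X)=\sum_{n\leq X}\lambda(n)e(\alpha n^\beta),
\end{equation*}
where $e(x)=e^{2\pi ix}$, $\alpha$ is real and $\beta>0$. The trivial bound $S(X)\ll X$ follows from the Rankin--Selberg estimate
\begin{equation}\label{RS}
\sum_{n\leq X}|\lambda(n)|^2\ll X.
\end{equation}

If the phase has size $T=|\alpha|X^\beta$, then the functional equation transforms $S(X)$ into a sum of length about $T^m/X$. For $\beta=1/m$ this produces the resonance observed by Iwaniec, Luo and Sarnak~\cite{ILS} when $m=2$, and studied in general by Kaczorowski and Perelli~\cite{KP}. For Maass forms of level one and $\beta>1/m$, the estimates of Ren and Ye~\cite{RY} give
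\begin{equation*}
S(X)\ll T^{m/2}+X^{1-1/m}.
\end{equation*}
This becomes trivial at $X=T^{m/2}$, where the two sums have the same length. The problem of saving a power at this length is set out by Lin and Sun~\cite[Section 1]{LS}. For a fixed monomial phase it reads as follows.

\begin{problem}\label{prob}
For $\alpha\neq0$ and $\beta=2/m$, show that $S(X)\ll X^{1-\delta}$ for some $\delta>0$.
\end{problem}

The case $m=2$ is classical, and Jutila's method~\cite{Ju} applies there to general phases. For $m=3$, Miller~\cite{Mi} treated linear phases, Munshi~\cite{Mu} the logarithmic phase, and Kumar, Mallesham and Singh~\cite{KMS} a range of $\beta$ containing $2/3$. In higher degree there are results for Rankin--Selberg convolutions, due to Huang, Sun and Zhang~\cite{HSZ} for $\GL(2)\times\GL(2)$ and to Lin and Sun~\cite{LS} for $\GL(3)\times\GL(2)$. These depend on the factorization of the coefficients. Nelson's subconvexity theorem~\cite{N} deals with the logarithmic phase for every $m$. We have found no solution of Problem~\ref{prob} in the literature for a general cusp form of any degree $m\geq4$.

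There is a parallel question in which the exponential is replaced by a trace function modulo a prime $q$, and the critical length is $q^{m/2}$. Power savings were obtained by Fouvry, Kowalski and Michel~\cite{FKM} for $m=2$, by Kowalski, Lin, Michel and Sawin~\cite{KLMS} for $m=3$, and by Lin, Michel and Sawin~\cite{LMS} for $\GL(3)\times\GL(2)$. The analogue of $e(\alpha\sqrt n)$ is the Kloosterman sum
\begin{equation*}
S(n,b;q)=\sum_{\substack{x\bmod q\\(x,q)=1}}e\Big(\frac{nx+b\overline{x}}{q}\Big).
\end{equation*}
On $\GL(4)$, the balanced Voronoi formula \cite{BLM,MZ} carries a sum of length $N$ with this twist to a similar sum of length $q^4/N$. Thus it gives nothing for $N\leq q^2$.

In this paper, we solve Problem~\ref{prob} for all cusp forms of level one on $\GL(4)$, with any $\delta<1/8$, and we prove an estimate of the same strength for Kloosterman sums. We express each sum as a period of an automorphic form over a unipotent group, and then bound the period by means of two other Fourier expansions of the form. The argument is special to these two twists and to degree four.

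\section{Unipotent periods and the main results}

From now on, $\pi$ is a cuspidal automorphic representation of $\GL(4)$ over $\mathbb{Q}$ which is unramified at every prime and has trivial central character. There is no condition at infinity, and we do not assume the Ramanujan conjecture. Implied constants may depend on $\pi$, on $\eps$ and on fixed test functions.

\begin{theorem}\label{thm1}
For all real $\alpha$ and all $X\geq1$ we have
\begin{equation*}
\sum_{n\leq X}\lambda(n)e(\alpha\sqrt n)\ll(1+|\alpha|)^{3/4}X^{7/8+\eps}.
\end{equation*}
\end{theorem}

For $|\alpha|\geq1$ the right-hand side is $X^{1/2+\eps}T^{3/4}$, so the estimate is non-trivial as soon as $X\geq T^{3/2+\eps}$. The symmetric cube lift gives an application to classical modular forms.

\begin{corollary}\label{cor}
Let $\lambda_f(n)$ be the normalized Hecke eigenvalues of a holomorphic cusp form $f$ for $\SL_2(\Z)$. Then for all real $\alpha$ and all $X\geq1$ we have
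\begin{equation*}
\sum_{n\leq X}\lambda_f(n^3)e(\alpha\sqrt n)\ll_{f}(1+|\alpha|)^{3/4}X^{7/8+\eps}.
\end{equation*}
\end{corollary}

The arithmetic counterpart of Theorem~\ref{thm1} is as follows.

\begin{theorem}\label{thm2}
Let $V$ be a smooth function with compact support in $(1/2,1)$. If $q$ is prime, $q\nmid b$ and $1\leq N\leq q^2$, then, uniformly in $b$,
\begin{equation*}
\sum_{n}\lambda(n)\frac{S(n,b;q)}{\sqrt q}V\Big(\frac nN\Big)\ll N^{1/2}q^{3/4+\eps}.
\end{equation*}
\end{theorem}

We now describe the periods behind these results. Let $\mathscr{V}$ be the space of functions on $\GL_4(\Z)\backslash\GL_4(\R)$ given by the smooth unramified vectors of $\pi$. They are invariant under the center and bounded, as are all their right derivatives. In Theorems~\ref{thm3} and~\ref{thm4}, the constants depend on $\phi\in\mathscr{V}$ only through the suprema of finitely many derivatives. In particular, they are uniform when $\phi$ is translated on the right by elements of a compact set.

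Write $G_2=\SL_2(\R)$, $\Gamma_2=\SL_2(\Z)$, and $n_{ij}(x)=1+xE_{ij}$, where the $E_{ij}$ are the matrix units. For real $2\times2$ matrices $Z$ and integral $2\times2$ matrices $B$, put
\begin{equation*}
u(Z)=\begin{pmatrix}1&Z\\0&1\end{pmatrix},\qquad
\phi_B(g)=\int_{[0,1]^4}\phi\big(u(Z)g\big)e\big(-\tr(BZ)\big)\,dZ.
\end{equation*}
We identify $Z$ with the derivative along $u(Z)$, that is, with an element of the span $\mathfrak{r}$ of $E_{13},E_{14},E_{23},E_{24}$. Given $L>0$ and $h=(h_1,h_2)\in G_2^2$, we write
\begin{equation*}
[h]=\diag(h_1,Lh_2),\qquad B[h]=h_2^{-1}Bh_1.
\end{equation*}
Changes of variable show that, for $\gamma_1,\gamma_2\in\Gamma_2$ and $Z\in\mathfrak r$,
\begin{align}
\phi_B\big(\diag(\gamma_1,\gamma_2)g\big)&=\phi_{\gamma_2^{-1}B\gamma_1}(g),\label{equi}\\
(Z\phi)_B([h])&=2\pi iL^{-1}\tr\big(B[h]Z\big)\,\phi_B([h]).\label{deriv}
\end{align}
In Section 4 we estimate the coefficients with a given determinant.

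\begin{theorem}\label{thm3}
Let $\phi\in\mathscr{V}$, and let $D$ be an integer with $0<|D|\ll L^2$. Then
\begin{equation*}
\int_{(\Gamma_2\backslash G_2)^2}\ \sum_{\det B=D}\big|\phi_B([h])\big|\,dh\ll L^{1/2+\eps}.
\end{equation*}
\end{theorem}

Next let $\mathscr{N}$ be the group of unipotent upper triangular matrices $(x_{ij})$ in $\GL_4(\R)$, and let $U$ be the Heisenberg subgroup on which $x_{23}=0$. For a column vector $v$ and a row vector $w$ in $\Z^2$, define
\begin{equation*}
\phi_{v,w}(g)=\int_{U(\Z)\backslash U}\phi(ug)\,e(-v_1x_{12}-v_2x_{13}-w_1x_{24}-w_2x_{34})\,du.
\end{equation*}
In Section 5 we deduce the following bound from Theorem~\ref{thm3}.

\begin{theorem}\label{thm4}
Let $t=\diag(t_1,t_2,t_3,t_4)$ have positive entries with $t_2\geq t_3/2$, and put
\begin{equation*}
Q=\frac{t_4}{t_1},\qquad L^2=\frac{t_3t_4}{t_1t_2}.
\end{equation*}
Suppose that $v_2$ and $w_1$ are coprime and that $0<|v_2w_1|\ll L^2$. Then for $\phi\in\mathscr{V}$ and fixed $Z\in\mathfrak{r}$ we have
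\begin{equation*}
(Z\phi)_{v,w}(t)\ll Q^{-1}L^{1/2+\eps}\ll Q^{-3/4+\eps}.
\end{equation*}
\end{theorem}

In Section 6 we show that our sums are periods of this kind, and complete the proofs.

Several of the ingredients have earlier sources. The unfolding in Section 6 is that of the Rankin--Selberg integrals of Jacquet, Piatetski-Shapiro and Shalika~\cite{JPSS}, and it yields the sum on one side of the balanced Voronoi formula \cite{BLM,MZ}. The passage from $\phi_{v,w}$ to $\phi_B$ is related to the exchange of roots in the exterior square integral of Jacquet and Shalika~\cite{JS}. The proof of Theorem~\ref{thm3} adapts the idea of Kohnen~\cite{K}, who bounded the Fourier coefficients of Siegel modular forms by applying Poincar\'e series and Kloosterman sums to their Fourier--Jacobi coefficients.

\section{Lemmas}

The Whittaker function of $\phi\in\mathscr{V}$ is
\begin{equation*}
W_\phi(g)=\int_{\mathscr{N}(\Z)\backslash\mathscr{N}}\phi(ug)\,e(-x_{12}-x_{23}-x_{34})\,du.
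\end{equation*}
We need Jacquet's theorem on the Kirillov model of a generic unitary representation \cite{J} (see also \cite{Ke}), in the following form.

\begin{lemma}\label{kirillov}
Let $W$ be a smooth function on $\GL_3(\R)$, compactly supported modulo the unipotent upper triangular matrices $u=(x_{ij})$, with $W(ug)=e(x_{12}+x_{23})W(g)$. Then there is a $\phi\in\mathscr{V}$ such that $W_\phi(\diag(g,1))=W(g)$ for all $g\in\GL_3(\R)$.
\end{lemma}

The other two lemmas concern vector-valued functions on $G_2$. Let $m\geq1$ and $D\neq0$ be integers, and let $m'$ be the product of the primes $p$ with $p\,\|\,m$ and $p\nmid D$. The group $\Gamma_2$ acts unitarily on $\mathscr{H}_m=\ell^2\big((\Z/m\Z)^2\big)$ by $(\varrho(\gamma)F)(v)=F(\gamma^{-1}v)$. For $c\geq1$ define the operator
\begin{equation*}
K_c=\frac1{m^2}\sum_{\substack{a,d\bmod mc\\ad\equiv1\bmod c}}e\Big(\frac{D(a+d)}{mc}\Big)\varrho(\gamma_{a,d})^{-1},\qquad
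\gamma_{a,d}=\begin{pmatrix}a&(ad-1)/c\\c&d\end{pmatrix}.
\end{equation*}
The norm of a matrix or an operator always means its operator norm, and $\tau$ is the divisor function.

\begin{lemma}\label{kloost}
For $C,M\geq1$ we have
\begin{equation*}
\sum_{c\leq C}\frac{\|K_c\|}{c}\ll|mCD|^\eps\Big(\frac{C}{m'}\Big)^{1/2}
\quad\text{and}\quad
\sum_{m\leq M}\frac1{\sqrt{m'}}\ll|MD|^\eps M^{1/2}.
\end{equation*}
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, $K_c$ is the tensor product over $p\mid mc$ of the operators
\begin{equation*}
K_{c,p}=p^{-2\mu}\sum_{\substack{a,d\bmod p^{\mu+\kappa}\\ad\equiv1\bmod p^\kappa}}e\Big(\frac{D_p(a+d)}{p^{\mu+\kappa}}\Big)\varrho(\gamma_{a,d})^{-1}
\end{equation*}
on $\mathscr{H}_{p^\mu}$. Here $p^\mu\|m$, $p^\kappa\|c$, and $D_p$ is $D$ times an integer prime to $p$. Write $c=c_1c_2$ with $c_1\mid m^\infty$ and $(c_2,m)=1$. The primes dividing $c_2$ together give the scalar $S(D',D';c_2)$, where $D'\equiv D\overline{mc_1}\bmod c_2$. By Weil's bound its modulus is at most $\tau(c_2)(D,c_2)^{1/2}c_2^{1/2}$. For $p\mid m$, counting terms gives $\|K_{c,p}\|\leq p^\kappa$.

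Suppose now that $p\mid m'$ and $p\nmid c$. For $v=(j,r)^t$ and $v'=(j',r')^t$, the congruence $\gamma_{a,d}v\equiv v'\bmod p$ is equivalent to
\begin{equation*}
dr\equiv r'-cj,\qquad ar'\equiv r+cj'.
\end{equation*}
The $(v,v')$ entry of $K_{c,p}$ therefore vanishes if $p\mid rr'$, since one of $a,d$ is then free. Otherwise it is
\begin{equation*}
p^{-2}e\Big(\frac{D_p(r'\overline r+r\overline{r'})}p\Big)e\Big(\frac{D_pc(j'\overline{r'}-j\overline r)}p\Big).
\end{equation*}
The functions $p^{-1/2}e(-D_pcj\overline r/p)$, one supported on each non-zero class $r$, are orthonormal. Hence $K_{c,p}$ has the same norm as the matrix with entries $p^{-1}e(D_p(r'\overline r+r\overline{r'})/p)$. This is a multiplicative convolution, with eigenvalues $p^{-1}\sum_x\chi(x)e(D_p(x+\overline x)/p)$. Weil's bound for twisted Kloosterman sums (see \cite[Chapter 11]{IK}) gives $\|K_{c,p}\|\leq2p^{-1/2}$.

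The product of the primes just treated is at least $m'/c_1$. Thus
\begin{equation*}
\frac{\|K_c\|}c\leq\tau(m)\tau(c_2)\Big(\frac{c_1(D,c_2)}{m'c_2}\Big)^{1/2}.
\end{equation*}
The sum of $((D,c_2)/c_2)^{1/2}$ over $c_2\leq C/c_1$ is $\ll\tau(|D|)(C/c_1)^{1/2}$, and there are $O((mC)^\eps)$ values of $c_1$. This proves the first estimate. For the second, write $m=km'$. Then $k$ is a squarefull number times a divisor of $D$, and the sum is
\begin{equation*}
\ll M^{1/2}\sum_{k\leq M}k^{-1/2}\ll M^{1/2}\tau(|D|)\log2M,
\end{equation*}
where $k$ runs over numbers of this form.
\end{proof}

Put $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$, $a(y)=\diag(y^{1/2},y^{-1/2})$ and $\Gamma_\infty=n(\Z)$. Let $\mathbf p(h)$ be the bottom row of $h\in G_2$. It determines the coset $n(\R)h$, and we take the Haar measure $dh=dx\,d\mathbf p$, where $d\mathbf p$ is Lebesgue measure on $\R^2$. Fix a compact neighborhood $\Omega$ of the identity in $G_2$. Since $\mathbf p(a(y)\omega)=y^{-1/2}\mathbf p(\omega)$, every function $H\geq0$ on $\Gamma_\infty\backslash G_2$ satisfies
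\begin{equation}\label{thick}
\int_\Omega\int_0^1H\big(n(x)a(y)\omega\big)\,dx\,d\omega\ll y\int_{\substack{\Gamma_\infty\backslash G_2\\\mathbf p(h)\in\mathscr{A}_y}}H(h)\,dh,
\end{equation}
where $\mathscr{A}_y$ is an annulus of the form $|\mathbf p|\asymp y^{-1/2}$.

\begin{lemma}\label{poincare}
Let $F:G_2\to\mathscr{H}_m$ be bounded and continuous, with $F(\gamma h)=\varrho(\gamma)F(h)$ for $\gamma\in\Gamma_2$. Put $\nu=D/m$ and
\begin{equation*}
F^\nu(h)=\frac1m\int_0^mF\big(n(x)h\big)e(-\nu x)\,dx.
\end{equation*}
Then for $0<y\ll1$ we have
\begin{equation*}
\int_\Omega\big\|F^\nu(a(y)\omega)\big\|^2d\omega\ll\bigg(y+\Big|\frac{mD}y\Big|^\eps\Big(\frac y{m'}\Big)^{1/2}\bigg)\int_{\Gamma_2\backslash G_2}\|F(h)\|^2dh.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\Psi(h)=F^\nu(h)$ if $\mathbf p(h)\in\mathscr{A}_y$, and $\Psi(h)=0$ otherwise. Put $I=\int_{\Gamma_\infty\backslash G_2}\|\Psi\|^2$. By \eqref{thick}, the integral to be estimated is $\ll yI$. We have $\Psi(n(x)h)=e(\nu x)\Psi(h)$, and the values of $\Psi$ lie in the eigenspace of $\varrho(n(1))$ with eigenvalue $e(\nu)$. The orthogonal projection onto this space is
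\begin{equation*}
\Pi=\frac1m\sum_{j\bmod m}e(\nu j)\varrho(n(j))^{-1}.
\end{equation*}
Form the Poincar\'e series $P(h)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_2}\varrho(\gamma)^{-1}\Psi(\gamma h)$. Unfolding gives $\int_{\Gamma_2\backslash G_2}\langle F,P\rangle=I$, so that
\begin{equation}\label{CS}
I^2\leq\int_{\Gamma_2\backslash G_2}\|F\|^2\int_{\Gamma_2\backslash G_2}\|P\|^2.
\end{equation}

The last integral unfolds to $\int_{\Gamma_\infty\backslash G_2}\langle P,\Psi\rangle$. The terms $\gamma=\pm1$ contribute at most $2I$. If the lower left entry $c$ of $\gamma$ is non-zero, then
\begin{equation*}
\gamma=n(a/c)\,\sigma_c\,n(d/c),\qquad \sigma_c=\begin{pmatrix}0&-1/c\\c&0\end{pmatrix}.
\end{equation*}
For $c>0$ we have $\Pi\sum_{d\bmod c}e(\nu(a+d)/c)\varrho(\gamma)^{-1}\Pi=K_c$. On unfolding the right action of $\Gamma_\infty$, we find that the terms with this $c$ contribute
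\begin{equation}\label{cterm}
\int_{G_2}\big\langle K_c\Psi(\sigma_ch),\Psi(h)\big\rangle\,dh.
\end{equation}
The same holds for $-c$, with $\varrho(-1)K_c$ and $\sigma_{-c}$ in place of $K_c$ and $\sigma_c$.

The vector $\mathbf p(\sigma_ch)$ is $c$ times the top row of $h$. As $\det h=1$, the integrand vanishes unless $|c|\ll1/y$. Moreover, if $\mathbf p(h)\in\mathscr{A}_y$, then the set of $x$ with $\mathbf p(\sigma_cn(x)h)\in\mathscr{A}_y$ has measure $O(1/|c|)$. So the integral of $\|\Psi(h)\|^2$ over the set where both $\mathbf p(h)$ and $\mathbf p(\sigma_ch)$ lie in $\mathscr{A}_y$ is $O(I/|c|)$. By symmetry the same is true of $\|\Psi(\sigma_ch)\|^2$. Hence \eqref{cterm} is $\ll I\|K_c\|/c$, and
\begin{equation*}
\int_{\Gamma_2\backslash G_2}\|P\|^2\ll I\bigg(1+\sum_{1\leq c\ll1/y}\frac{\|K_c\|}c\bigg).
\end{equation*}
The result follows from \eqref{CS} and Lemma~\ref{kloost}.
\end{proof}

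\section{Proof of Theorem \ref{thm3}}

\subsection{Initial setup}

The hypothesis implies that $L\gg1$. We cover $\Gamma_2\backslash G_2$ by the matrices $n(x)a(y)\kappa$ with $0\leq x\leq1$, $y\geq1/2$ and $\kappa\in\mathrm{SO}(2)$. The measure is a constant times $y^{-2}dx\,dy\,d\kappa$, and the rotations may be absorbed into $\phi$. So fix $y_1,y_2\geq1/2$, and put
\begin{equation*}
Y=\sqrt{y_1y_2},\qquad h_i=n(x_i)a(y_i)\quad(i=1,2).
\end{equation*}
For $R\geq L$ define
\begin{equation*}
J_R(\phi)=\int_0^1\int_0^1\sum_{\substack{\det B=D\\\|B[h]\|\leq R}}\big|\phi_B([h])\big|\,dx_1dx_2.
\end{equation*}
We shall prove that
\begin{equation}\label{JR}
J_R(\phi)\ll R^{1+\eps}L^{-1/2}Y^{1/2}.
\end{equation}
This is enough. Indeed, if $2^{j-1}L<\|B[h]\|\leq2^jL$, then \eqref{deriv} gives
\begin{equation*}
|\phi_B([h])|\ll4^{-j}\sum_{Z,Z'}\big|(ZZ'\phi)_B([h])\big|,
\end{equation*}
with $Z$ and $Z'$ running over a basis of $\mathfrak r$. Summing over $j$, we see that the integral without the condition on $\|B[h]\|$ is $\ll L^{1/2+\eps}Y^{1/2}$. Finally, $Y^{1/2}$ is integrable against $(y_1y_2)^{-2}dy_1dy_2$.

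Write $B=\left(\begin{smallmatrix}r&k\\m&s\end{smallmatrix}\right)$, so that $m$ is the frequency of $x_{14}$. Then
\begin{equation}\label{entries}
n(-x_2)Bn(x_1)=\begin{pmatrix}r^*&k^*\\m&s^*\end{pmatrix},\qquad
B[h]=\begin{pmatrix}r^*\sqrt{y_1/y_2}&k^*/Y\\mY&s^*\sqrt{y_2/y_1}\end{pmatrix},
\end{equation}
where $r^*=r-mx_2$, $s^*=s+mx_1$ and $r^*s^*-mk^*=D$. Only $|m|\leq R/Y$ can occur in $J_R(\phi)$. Let $\mu_m$ be the number of matrices in $J_R(\phi)$ with a given $m$, averaged over $x_1$ and $x_2$. Also let
\begin{equation*}
\mathscr{E}_{m,D}=\int_0^1\int_0^1\sum_{\substack{\det B=D\\B_{21}=m}}\big|\phi_B([h])\big|^2dx_1dx_2.
\end{equation*}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{split}
J_R(\phi)\leq\sum_{|m|\leq R/Y}\mu_m^{1/2}\mathscr{E}_{m,D}^{1/2}.
\end{equation}

\subsection{The estimation of $\mu_m$}

We claim that
\begin{equation}\label{mu}
\mu_m\ll R^{1+\eps}Y.
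\end{equation}
If $m=0$, then $rs=D$. There are $2\tau(|D|)$ choices for $(r,s)$, and each allows $O(RY)$ values of $k$, so \eqref{mu} holds.

If $m\neq0$, then $B$ is determined by $(r,s)$, and $rs\equiv D\bmod m$. This congruence has at most $\sum_{r\bmod m}(r,m)\leq|m|\tau(|m|)$ solutions. As $(r,s)$ runs over one class and $(x_1,x_2)$ over $[0,1]^2$, the point $(r^*,s^*)$ covers $\R^2$ once, and $dx_1dx_2=m^{-2}dr^*ds^*$. By \eqref{entries} it is confined to the region
\begin{equation*}
|r^*|\leq R\sqrt{y_2/y_1},\qquad|s^*|\leq R\sqrt{y_1/y_2},\qquad|r^*s^*-D|\leq|m|RY,
\end{equation*}
whose area is $\ll|m|RY\log(2+R)$. This proves \eqref{mu}.

\subsection{The estimation of $\mathscr{E}_{m,D}$}

Parseval's identity gives $\mathscr{E}_{0,D}\ll1$. Suppose now that $m\neq0$, and define
\begin{equation*}
\phi_m=\sum_{B_{21}=m}\phi_B,\qquad\phi_{m,D}=\sum_{\substack{\det B=D\\B_{21}=m}}\phi_B.
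\end{equation*}
By \eqref{equi}, both functions are left invariant under $\mathscr{N}(\Z)$. In this subsection $G_2$ is embedded in $\GL_4(\R)$ as the middle $2\times2$ block. The function $\phi_m$ is the $m$-th Fourier coefficient of $\phi$ along the center $n_{14}(\R)$ of $U$, so it is also left invariant under $\Gamma_2$.

We can write $[a(y_1),a(y_2)]=a(y)t_0$, where $y=1/(LY)$ and $t_0$ is a diagonal matrix commuting with $G_2$. By Parseval's identity, $\mathscr{E}_{m,D}$ is the integral of $|\phi_{m,D}(ua(y)t_0)|^2$ over $u\in\mathscr{N}(\Z)\backslash\mathscr{N}$. Sobolev's inequality on $\Omega$ now shows that
\begin{equation}\label{sob}
\mathscr{E}_{m,D}\ll\sum_{\psi}\int_\Omega\int_0^1\int_{U(\Z)\backslash U}\big|\psi_{m,D}\big(u\,n(z)a(y)\omega t_0\big)\big|^2du\,dz\,d\omega,
\end{equation}
where $\psi$ runs over the derivatives of $\phi$ of order at most two along a basis of the Lie algebra of $G_2$.

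For a row vector $x$ and a column vector $\xi$ in $\R^2$, put
\begin{equation*}
\mathbf r(x)=n_{12}(x_1)n_{13}(x_2),\qquad\mathbf c(\xi)=n_{24}(\xi_1)n_{34}(\xi_2).
\end{equation*}
Then $\mathbf r(x)\mathbf c(\xi)=\mathbf c(\xi)\mathbf r(x)n_{14}(x\xi)$. Let $f$ be either $\psi_m$ or $\psi_{m,D}$. For a column vector $v\in\Z^2$ and $h\in G_2$, define
\begin{equation*}
f^v(g)=\int_{[0,1]^2}f\big(\mathbf r(x)g\big)e(-xv)\,dx,\qquad
F_f(h,\xi)(v)=f^v\big(\mathbf c(v/m)\,h\,\mathbf c(\xi)\,t_0\big).
\end{equation*}
The commutation relation gives $f^v(\mathbf c(\xi)g)=f^{v-m\xi}(g)$ for $\xi\in\Z^2$. Therefore $F_f(h,\xi)(v)$ depends only on $v\bmod m$, and $F_f(h,\xi)\in\mathscr{H}_{|m|}$. Apply Parseval's identity in $x$, unfold, and note that $\mathbf c(v/m)h\,\mathbf c(\xi)=\mathbf c(v/m+h\xi)h$. This gives
\begin{equation}\label{theta}
\int_{U(\Z)\backslash U}|f(uht_0)|^2du
=\sum_{v\bmod m}\int_{\R^2}\big|f^v(\mathbf c(\xi)ht_0)\big|^2d\xi
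=\int_{\R^2}\|F_f(h,\xi)\|^2d\xi.
\end{equation}

Write $F=F_{\psi_m}$. For $f=\psi_m$ and $\gamma\in\Gamma_2$ we have $f^v(\gamma g)=f^{\gamma^{-1}v}(g)$, and hence $F(\gamma h,\xi)=\varrho(\gamma)F(h,\xi)$. We claim also that
\begin{equation}\label{freq}
F_{\psi_{m,D}}\big(n(z)h,\xi\big)=e(-Dz/m)\,F_{\psi_{m,D}}(h,\xi).
\end{equation}
To see this, note that $(\psi_{m,D})^v$ involves only those $B$ with $r=v_2$. They occur through the values
\begin{equation*}
\psi_B\big(n_{12}(x_1)\mathbf c(v/m)\,n_{23}(z)\,g\big).
\end{equation*}
Moving $n_{23}(z)$ to the left produces the factor $e(k^*z)$, with $k^*$ as in \eqref{entries} for $x_2=r/m$. For this $x_2$ we have $r^*=0$, so $k^*=-D/m$. This proves \eqref{freq}.

The same calculation applies to every determinant, and $\psi_m$ is the sum of the corresponding pieces. Thus $F_{\psi_{m,D}}(\cdot,\xi)$ is the Fourier coefficient $F^\nu(\cdot,\xi)$ with $\nu=-D/m$. We insert \eqref{theta} into \eqref{sob}, apply Lemma~\ref{poincare} for each $\xi$, and use \eqref{theta} again. Since $|m|$, $|D|$ and $1/y$ are all $O(R^2)$, we obtain
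\begin{equation}\label{Emd}
\mathscr{E}_{m,D}\ll\beta_m\mathscr{E}_m,\qquad\beta_m=y+R^\eps(y/m')^{1/2},
\end{equation}
where $m'$ is formed from $|m|$ and
\begin{equation*}
\mathscr{E}_m=\sum_\psi\int_{\Gamma_2\backslash G_2}\int_{U(\Z)\backslash U}|\psi_m(uht_0)|^2du\,dh.
\end{equation*}

\subsection{Completion of the proof}

The functions $\psi$ are bounded, so $\sum_m\mathscr{E}_m\ll1$ by Parseval's identity. The second part of Lemma~\ref{kloost} gives
\begin{equation*}
\sum_{0<|m|\leq R/Y}\beta_m\ll R^\eps\bigg(\frac{R}{LY^2}+\Big(\frac{R}{LY^2}\Big)^{1/2}\bigg)\ll\frac{R^{1+\eps}}{LY}.
\end{equation*}
Combining \eqref{split}, \eqref{mu} and \eqref{Emd}, we find that
\begin{equation*}
J_R(\phi)\ll\mu_0^{1/2}+\bigg(\sum_{0<|m|\leq R/Y}\mu_m\beta_m\bigg)^{1/2}\ll(R^{1+\eps}Y)^{1/2}+R^{1+\eps}L^{-1/2}.
\end{equation*}
As $R\geq L$ and $Y\gg1$, this proves \eqref{JR}, and with it Theorem~\ref{thm3}.

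\medskip
\noindent{\sc Remark.} About $L^2$ matrices contribute to the sum in Theorem~\ref{thm3}, so Parseval's identity alone bounds it by $L^{1+\eps}$. Used in the rest of the paper, that bound would give only $X^{1+\eps}$ in Theorem~\ref{thm1}. The saving comes entirely from the Kloosterman sums in Lemma~\ref{kloost}.

\section{Proof of Theorem \ref{thm4}}

Put $r=v_2$, $s=w_1$, $D=rs$ and $B_k=\left(\begin{smallmatrix}r&k\\0&s\end{smallmatrix}\right)$. Expanding in the variable $x_{23}$, we have
\begin{equation}\label{expand}
\phi_{v,w}(g)=\int_0^1\int_0^1\sum_{k\in\Z}\phi_{B_k}\big(n_{12}(x_1)n_{34}(x_2)g\big)e(-v_1x_1-w_2x_2)\,dx_1dx_2.
\end{equation}
The matrix $t$ is a scalar multiple of $[a(y_1),a(y_2)]$, where $y_1=t_1/t_2$ and $y_2=t_3/t_4$. Note that
\begin{equation}\label{y1y2}
y_1y_2=L^2/Q^2,\qquad L^2\leq2Q.
\end{equation}

We apply Sobolev's inequality in $L^1$ to the function $(Z\phi)_{v,w}(t\,\diag(\omega_1,\omega_2))$ on $\Omega^2$. The group of matrices $\diag(\omega_1,\omega_2)$ normalizes $\mathfrak r$. So each derivative of $Z\phi$ that occurs is a sum of terms $Z'\psi$, with $Z'\in\mathfrak r$ and $\psi$ a derivative of $\phi$. From \eqref{expand}, \eqref{deriv} and \eqref{thick} it follows that
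\begin{equation}\label{unfolded}
(Z\phi)_{v,w}(t)\ll\frac{y_1y_2}L\sum_\psi\int_{\substack{(\Gamma_\infty\backslash G_2)^2\\\mathbf p(h_i)\in\mathscr{A}_{y_i}}}\sum_{k\in\Z}\big\|B_k[h]\big\|\,\big|\psi_{B_k}([h])\big|\,dh,
\end{equation}
where $\psi$ runs over a fixed finite set. Folding up the integral by means of \eqref{equi}, we see that it equals
\begin{equation*}
\int_{(\Gamma_2\backslash G_2)^2}\sum_{\det B=D}\mathscr{M}(B,h)\,\big\|B[h]\big\|\,\big|\psi_B([h])\big|\,dh.
\end{equation*}
Here $\mathscr{M}(B,h)$ is the number of triples $(\gamma_1,\gamma_2,k)$, with $\gamma_i$ in a set of representatives for $\Gamma_\infty\backslash\Gamma_2$, such that
\begin{equation*}
\gamma_2B=B_k\gamma_1\qquad\text{and}\qquad\mathbf p(\gamma_ih_i)\in\mathscr{A}_{y_i}\quad(i=1,2).
\end{equation*}

We claim that
\begin{equation}\label{mult}
\mathscr{M}(B,h)\ll1+\frac{(y_1y_2)^{-1/2}}{\|B[h]\|}.
\end{equation}
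Suppose that there is such a triple, and write $\mathbf p_i=\mathbf p(\gamma_i)$. Comparing bottom rows gives $\mathbf p_2B=s\mathbf p_1$. Since $s\neq0$, the primitive vector $\mathbf p_2$ determines $\mathbf p_1$, and so the whole triple. It lies in the lattice of all $\mathbf p\in\Z^2$ with $\mathbf pB\equiv0\bmod s$. The entries of $B$ have no common factor, because $(r,s)=1$. Hence this lattice has index at least $|s|$. Furthermore,
\begin{equation*}
|\mathbf p_2h_2|\ll y_2^{-1/2},\qquad\big|\mathbf p_2h_2B[h]\big|=|s|\,|\mathbf p_1h_1|\ll|s|\,y_1^{-1/2}.
\end{equation*}
These inequalities place $\mathbf p_2$ in a symmetric convex region of area
\begin{equation*}
\ll|s|(y_1y_2)^{-1/2}\big/\|B[h]\|.
\end{equation*}
If the lattice points in the region lie on a line, at most two of them are primitive. If not, their number is at most a constant times the area divided by the index, by Minkowski's second theorem. This proves \eqref{mult}.

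Finally, \eqref{deriv} shows that $\|B[h]\|\,|\psi_B([h])|\ll L\sum_{Z'}|(Z'\psi)_B([h])|$, with $Z'$ running over a basis of $\mathfrak r$. Inserting this and \eqref{mult} into \eqref{unfolded}, and applying Theorem~\ref{thm3}, we obtain
\begin{equation*}
(Z\phi)_{v,w}(t)\ll\bigg(y_1y_2+\frac{(y_1y_2)^{1/2}}L\bigg)L^{1/2+\eps}.
\end{equation*}
By \eqref{y1y2} the first factor is $O(1/Q)$, and Theorem~\ref{thm4} follows.

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

\subsection{Initial setup}

We treat two cases together:
\begin{enumerate}
\item[(a)] $q=1$, $b=0$ and $T\geq1$;
\item[(b)] $q$ is prime, $q\nmid b$, $T=1$ and $N\leq q^2$.
\end{enumerate}
Put $Q=qT$, and fix $\Phi\in C_c^\infty\big((1/2,1)\times(0,\infty)\big)$. Let
\begin{equation*}
\mathscr{S}=\sum_{n\geq1}\lambda(n)S(n,b;q)\int_0^\infty\Phi\Big(\frac nN,y\Big)e\Big(-Ty-\frac{Tn}{Ny}\Big)dy.
\end{equation*}
Our aim is to show that
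\begin{equation}\label{goal}
\mathscr{S}\ll qN^{1/2}Q^{1/4+\eps}\qquad\text{if}\quad Q^{3/2}\leq N\leq Q^{20/7}.
\end{equation}
We may suppose that $Q$ is large.

We first choose the automorphic form. The groups $\GL_2(\R)$ and $\GL_3(\R)$ are now embedded in the upper left corner of $\GL_4(\R)$. Fix $\eta\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$, and define a function on $\GL_2(\R)$ by
\begin{equation*}
W_\Phi\bigg(n(x)\begin{pmatrix}\delta/y&0\\z&y\end{pmatrix}\bigg)=e(x)\,\delta^{3/2}\Phi(\delta,y)\,\eta(z).
\end{equation*}
It is understood to vanish unless the determinant $\delta$ and the lower right entry $y$ are both positive. Every element of $\GL_3(\R)$ with non-zero lower right entry can be written uniquely as
\begin{equation*}
n_{13}(x)n_{23}(x')\,g_0\begin{pmatrix}1&0&0\\0&1/z_3&0\\z_1&z_2&z_3\end{pmatrix},\qquad g_0\in\GL_2(\R).
\end{equation*}
We assign to it the value $e(x')W_\Phi(g_0)\eta_1(z_1,z_2,z_3)$, where $\eta_1\in C_c^\infty(\R^2\times(0,\infty))$ equals $1$ near $(0,0,1)$. To all other elements we assign the value zero. By Lemma~\ref{kirillov}, this function is the restriction of the Whittaker function of some $\phi^\Phi\in\mathscr{V}$.

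On $\GL_2(\R)$ this Whittaker function $W$ equals $W_\Phi$, and its right derivatives satisfy
\begin{equation}\label{action}
\begin{gathered}
E_{23}W=2\pi iy\,W,\qquad E_{34}W=2\pi i\,W,\\
E_{24}W=E_{32}W=(E_{22}-E_{33})W=0.
\end{gathered}
\end{equation}
The formulas for $E_{23}$, $E_{34}$ and $E_{24}$ follow from the transformation law under $\mathscr{N}$. The other two hold because $\eta_1$ is constant near $(0,0,1)$.

\subsection{The sum $\mathscr{S}$ as a period}

Take
\begin{equation*}
v=\begin{pmatrix}b\\q\end{pmatrix},\quad w=(0,1),\quad\theta=\frac bq-\frac{QT}N,\quad g=n_{23}(\theta)\,\diag\Big(\frac1Q,\frac QN,1,1\Big).
\end{equation*}
We shall show that every $\phi\in\mathscr{V}$ with $W_\phi=W_\Phi$ on $\GL_2(\R)$ satisfies
\begin{equation}\label{period}
\phi_{v,w}(g)=\frac{\mathscr{S}}{qQN^{1/2}}.
\end{equation}

Let $\phi^{[j,k]}$ be the Fourier coefficient of $\phi$ along the subgroup $x_{12}=0$ of $\mathscr{N}$, for the character $e(jx_{13}+kx_{23}+x_{34})$. For $\gamma\in\Gamma_2$ we have $\phi^{[j,k]}(\gamma g')=\phi^{[(j,k)\gamma]}(g')$. Expanding in $x_{23}$ and unfolding the integral over $x_{12}$, we get
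\begin{equation}\label{unf}
\phi_{v,w}(g)=\sum_{k\bmod q}\int_\R\phi^{[q,k]}\big(n(x)g\big)e(-bx)\,dx.
\end{equation}
Since $\phi$ is cuspidal, for $d\geq1$ the expansion in $x_{12}$ takes the form
\begin{equation*}
\phi^{[0,d]}(g')=\sum_{n\neq0}c(n,d)\,W_\phi\big(\diag(nd,d,1,1)g'\big).
\end{equation*}
Here $c(n,1)=\lambda(|n|)|n|^{-3/2}$, by Shintani's formula~\cite{Sh}.

In case (b), the term $k=0$ of \eqref{unf} leads to $d=q$. It then involves only values of $W_\Phi$ at matrices of determinant $nq^2/N$, and these vanish because $N\leq q^2$. So in both cases only the terms with $(k,q)=1$ remain. For such $k$ choose $\gamma\in\Gamma_2$ with bottom row $(q,k)$, and let $\overline k$ be its upper left entry. Then $\phi^{[q,k]}(g')=\phi^{[0,1]}(\gamma g')$ and
\begin{equation*}
\gamma\,n(x-k/q)=n(\overline k/q)\begin{pmatrix}0&-1/q\\q&qx\end{pmatrix}.
\end{equation*}
Replacing $x$ by $x-k/q$ gives the factor $e((n\overline k+bk)/q)$. Moving $n_{23}(\theta)$ to the left gives the factor $e(\theta qx)$. Therefore
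\begin{equation*}
\phi_{v,w}(g)=\sum_{n\geq1}\frac{\lambda(n)}{n^{3/2}}S(n,b;q)\int_\R W_\Phi\begin{pmatrix}0&-nT/N\\1/T&qQx/N\end{pmatrix}e\big((\theta q-b)x\big)\,dx.
\end{equation*}
Put $y=qQx/N$ and $\delta=n/N$. Then $(\theta q-b)x=-Ty$, and
\begin{equation*}
\begin{pmatrix}0&-\delta T\\1/T&y\end{pmatrix}=n\Big(-\frac{\delta T}y\Big)\begin{pmatrix}\delta/y&0\\1/T&y\end{pmatrix}.
\end{equation*}
Since $\eta(1/T)=1$, we obtain \eqref{period}.

\subsection{The estimation of $\mathscr{S}$}

Let $h=n(\theta)\diag(Q/N,1)$ be the middle block of $g$. By reduction theory there is a $\gamma\in\Gamma_2$ such that
\begin{equation*}
\gamma h=\diag(t_2,t_3)\,\omega,\qquad t_2\geq\tfrac{\sqrt3}2\,t_3>0,\qquad t_2t_3=Q/N,
\end{equation*}
where $\omega=(\omega_{ij})\in n([-1,1])\,\mathrm{SO}(2)$. In particular $\omega_{21}^2+\omega_{22}^2=1$. Regard $\gamma$ and $\omega$ as lying in the middle block, and write $\phi^\omega(g')=\phi(g'\omega)$. Put
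\begin{equation*}
t=\diag(1/Q,t_2,t_3,1),\qquad v'=\gamma v,\qquad w'=w\gamma^{-1}.
\end{equation*}
Then $\gamma g=t\omega$, so for any $\phi\in\mathscr{V}$ and $Z\in\mathfrak r$ we have
\begin{equation}\label{transport}
\big((\omega^{-1}Z\omega)\phi\big)_{v,w}(g)=(Z\phi^\omega)_{v',w'}(t).
\end{equation}

We check the hypotheses of Theorem~\ref{thm4}, in which now $L^2=Qt_3/t_2$. We have $h^{-1}v=(Q,q)^t$ and $wh=(0,1)$. Since $\omega$ lies in a fixed compact set, this implies that
\begin{equation*}
\frac{|v_1'|}{t_2}+\frac{|v_2'|}{t_3}\asymp Q,\qquad|w_1'|t_2+|w_2'|t_3\asymp1.
\end{equation*}
Thus $|v_2'w_1'|\ll L^2$. The vectors $v'$ and $w'$ are primitive. If $w_1'=0$, then $t_3\asymp1$, whence $t_2\gg1$ and $N\ll Q$. If $v_2'=0$, then $t_2\asymp1/Q$, whence $t_3\ll1/Q$ and $N\gg Q^3$. Both are impossible in the range \eqref{goal}. Finally $w'v'=wv=q$, so $(v_2',w_1')$ divides $q$. In case (b) it cannot equal $q$, because $0<|v_2'w_1'|\ll Q=q$. Hence $v_2'$ and $w_1'$ are coprime.

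Now put $\Phi_1(\delta,y)=\Phi(\delta,y)/y$, and consider
\begin{equation*}
\phi=\frac1{2\pi i}\Big((\omega^{-1}E_{23}\omega)\phi^{\Phi_1}-\omega_{21}(\omega^{-1}E_{24}\omega)\phi^{\Phi}\Big).
\end{equation*}
The matrix $\omega^{-1}E_{23}\omega$ is $\omega_{22}^2E_{23}$ plus a combination of $E_{32}$ and $E_{22}-E_{33}$. Also $\omega^{-1}E_{24}\omega=\omega_{22}E_{24}-\omega_{21}E_{34}$. By \eqref{action}, on $\GL_2(\R)$ we therefore have
\begin{equation*}
W_\phi=(\omega_{22}^2+\omega_{21}^2)W_\Phi=W_\Phi.
\end{equation*}
So \eqref{period} holds for this $\phi$. On the other hand, \eqref{transport} and Theorem~\ref{thm4}, applied to the translates of the two fixed forms $\phi^\Phi$ and $\phi^{\Phi_1}$, give $\phi_{v,w}(g)\ll Q^{-3/4+\eps}$. This proves \eqref{goal}.

\subsection{The deduction of Theorem \ref{thm2}}

If $N\leq q^{3/2}$, the result follows from \eqref{RS} and Weil's bound. Otherwise we use \eqref{goal} in case (b) with
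\begin{equation*}
\Phi(\delta,y)=V(\delta)\eta_2(y)\,e(y+\delta/y),
\end{equation*}
where $\eta_2\in C_c^\infty(0,\infty)$ has integral $1$. Then
\begin{equation*}
\mathscr{S}=\sum_n\lambda(n)S(n,b;q)V(n/N)\ll N^{1/2}q^{5/4+\eps},
\end{equation*}
as required.

\subsection{The deduction of Theorem \ref{thm1}}

Fix $V\in C_c^\infty(1/2,1)$ with $\int V(x)\,dx/x=1$. We first show that, for all real $\alpha$ and $N\geq1$,
\begin{equation}\label{smooth}
\sum_n\lambda(n)e(\alpha\sqrt n)V(n/N)\ll(1+|\alpha|)^{3/4}N^{7/8+\eps}.
\end{equation}
The numbers $\overline{\lambda(n)}$ are the coefficients of the contragredient of $\pi$, so we may suppose that $\alpha\leq0$. Put $T=|\alpha|\sqrt N/2$. If $T\geq N^{2/3}$, then \eqref{smooth} follows from \eqref{RS}.

Suppose next that $T\leq N^{7/20}$. Let $\widetilde V_T$ be the Mellin transform of $V(x)e(-2T\sqrt x)$. By Plancherel's theorem,
\begin{equation*}
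\int_\R|\widetilde V_T(i\xi)|^2\Big(1+\frac{|\xi|}{1+T}\Big)^8d\xi\ll1.
\end{equation*}
Mellin inversion on the imaginary axis, the convexity bound $L(i\xi,\pi)\ll(1+|\xi|)^{2+\eps}$ and the Cauchy--Schwarz inequality show that the sum in \eqref{smooth} is $\ll(1+T)^{5/2+\eps}\ll N^{7/8+\eps}$.

In the remaining range we have $T^{3/2}\leq N\leq T^{20/7}$. We use \eqref{goal} in case (a) with $\Phi(\delta,y)=\delta^{-1/4}V(\delta)\eta_3(y)$, where $\eta_3\in C_c^\infty(0,\infty)$ equals $1$ on $[1/2,1]$. The phase $y+\delta/y$ has a single, non-degenerate critical point, at $y=\sqrt\delta$. By stationary phase,
\begin{equation*}
\int_0^\infty\Phi(\delta,y)e\Big(-Ty-\frac{T\delta}y\Big)dy=\frac{e(-1/8)}{\sqrt{2T}}V(\delta)e\big(-2T\sqrt\delta\big)+O(T^{-3/2}),
\end{equation*}
uniformly for $1/2\leq\delta\leq1$. Hence the sum in \eqref{smooth} is
\begin{equation*}
\ll T^{1/2}|\mathscr{S}|+N/T\ll N^{1/2}T^{3/4+\eps}+N^{13/20},
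\end{equation*}
and \eqref{smooth} is proved.

To pass to a sharp cutoff, let $\chi$ be a smooth function equal to $1$ on $[-\sqrt X,\sqrt X]$ and to $0$ outside $[-\sqrt X-1,\sqrt X+1]$, with each derivative bounded independently of $X$. By \eqref{RS} and the Cauchy--Schwarz inequality, replacing the condition $n\leq X$ by the weight $\chi(\sqrt n)$ changes our sum by $O(X^{3/4})$. The weighted sum equals
\begin{equation*}
\int_1^{8X}\int_\R\widehat\chi(\xi)\sum_n\lambda(n)e\big((\alpha+\xi)\sqrt n\big)V(n/N)\,d\xi\,\frac{dN}N.
\end{equation*}
Since $\widehat\chi(\xi)\ll\min(\sqrt X,|\xi|^{-1},|\xi|^{-3})$, we have $\int|\widehat\chi(\xi)|(1+|\xi|)^{3/4}d\xi\ll\log2X$. Theorem~\ref{thm1} now follows from \eqref{smooth}.

\subsection{The deduction of Corollary \ref{cor}}

By Kim and Shahidi~\cite{KS}, the symmetric cube of $f$ is a cuspidal representation $\pi$ of the kind we are considering. Comparing Euler factors, we find that
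\begin{equation*}
\sum_{n\geq1}\frac{\lambda_f(n^3)}{n^s}=L(s,\pi)\prod_p\bigg(1+\frac{1-\lambda_f(p)^2}{p^{2s}}+\frac{\lambda_f(p)}{p^{3s}}\bigg).
\end{equation*}
Write the product as $\sum_d\kappa(d)d^{-s}$. By Deligne's bound it converges absolutely for $\Re(s)>1/2$. Applying Theorem~\ref{thm1} with $X/d$ and $\alpha\sqrt d$ in place of $X$ and $\alpha$, we obtain
\begin{equation*}
\sum_{n\leq X}\lambda_f(n^3)e(\alpha\sqrt n)\ll(1+|\alpha|)^{3/4}X^{7/8+\eps}\sum_{d\leq X}\frac{|\kappa(d)|}{d^{1/2+\eps}}.
\end{equation*}
The last sum is bounded, and the corollary follows.

\end{document}
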